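\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathrm N}
\newcommand{\oo}{\mathfrak o}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\dd}{\mathfrak d}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cO}{\mathscr O}
\newcommand{\cR}{\mathscr R}
\newcommand{\cS}{\mathscr S}
\newcommand{\cH}{\mathscr H}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cA}{\mathscr A}
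\newcommand{\cP}{\mathscr P}
\newcommand{\one}{\mathbf 1}
\newcommand{\lsim}{\lessapprox}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}

\title{Serre's problem and the fibration method in rank four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Serre asked in 1990 whether his upper bound for the number of soluble conics in a family is sharp. We prove that it is for every conic bundle of rank at most four over the projective line over a number field. This covers all Ch\^atelet surfaces. More generally, we prove the Loughran--Smeets conjecture for fibrations of rank at most four whose fibres are split by quadratic extensions. When the generic fibre is rationally connected, we also establish the fibration method for the Brauer--Manin obstruction for such fibrations.
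\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How many members of a one-parameter family of conics have a rational point? Let $k$ be a number field. By a \emph{fibration} we mean a dominant morphism $f:X\to\PP^1_k$, with $X$ smooth, projective and irreducible, whose generic fibre is geometrically integral. Let $H$ be the Weil height relative to $k$, so that $\asymp B^2$ points of $\PP^1(k)$ have height at most $B$. Put
\begin{align*}
N(f,B)&=\#\{t\in\PP^1(k):H(t)\leq B,\ X_t(k)\neq\varnothing\},\\
N_{\rm loc}(f,B)&=\#\{t\in\PP^1(k):H(t)\leq B,\ X_t(k_v)\neq\varnothing\text{ for all places }v\}.
\end{align*}

\begin{definition}
A scheme over a field is \emph{split} if it has a non-empty geometrically integral open subscheme. It is \emph{split by} an extension if it becomes split over that extension. The \emph{rank} of $f$ is the sum of the degrees of the closed points $m\in\PP^1_k$ for which $X_m$ is not split. Following \cite{LSm}, let $\delta_m(f)$ be the proportion of elements of the absolute Galois group of $k(m)$ that fix a geometric irreducible component of $X_m$ of multiplicity one, and let $\Delta(f)=\sum_m(1-\delta_m(f))$.
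\end{definition}

Over $\Q$, and for $\Delta(f)>0$, Loughran and Sofos \cite{LSo} showed that the number of primes $p$ with $X_t(\Q_p)=\varnothing$ obeys an Erd\H os--Kac law with mean $\Delta(f)\log\log B$. Sofos \cite{Gaps} then showed that the gaps between these primes have Poisson statistics. A Poisson process with this mean is empty with probability $(\log B)^{-\Delta(f)}$, so one expects
\begin{equation}\label{eq:conj}
N_{\rm loc}(f,B)\asymp\frac{B^2}{(\log B)^{\Delta(f)}}.
\end{equation}
This event is too rare to be detected by those limit laws. The upper bound in \eqref{eq:conj} was proved by Serre \cite{Serre} for conics over $\Q$, and by Loughran and Smeets \cite[Theorem 1.2]{LSm} for every fibration over a number field. Serre asked whether his bound is sharp. Loughran and Smeets conjectured \eqref{eq:conj} whenever some smooth fibre is everywhere locally soluble and every fibre has a component of multiplicity one.

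Over $\Q$, the lower bound is known for conic bundles of rank at most $3$ by Sofos \cite{Sofos16}, and for fibrations whose non-split fibres lie over rational points by Loughran and Matthiesen \cite{LM}. For families with many parameters see \cite{Sofos26}. We settle rank $4$, over every number field.

\begin{theorem}\label{thm:conic}
Let $f:X\to\PP^1_k$ be a conic bundle of rank at most $4$ over a number field $k$. Assume that some smooth fibre has a $k$-point. Then, as $B\to\infty$,
\[
N(f,B)\asymp\frac{B^2}{(\log B)^{n/2}},
\]
where $n$ is the number of closed points with a non-split fibre.
\end{theorem}

The theorem covers Ch\^atelet surfaces and conic bundles on quartic del Pezzo surfaces. For the Ch\^atelet surface $u^2+v^2=G(t,1)$ it reads as follows.

\begin{corollary}
Let $G\in\Z[x,y]$ be a quartic form that is irreducible over $\Q(\sqrt{-1})$. Assume that some non-zero value of $G$ is a sum of two squares. Then
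\[
\#\{(x,y)\in\Z^2\cap[-B,B]^2:\gcd(x,y)=1,\ G(x,y)\text{ is a sum of two squares}\}\asymp\frac{B^2}{\sqrt{\log B}}.
\]
\end{corollary}

Theorem \ref{thm:conic} is a special case of the next result, in which the fibres may have any dimension and any geometry.

\begin{theorem}\label{thm:LS}
Let $f:X\to\PP^1_k$ be a fibration over a number field. Assume that the closed points $m$ with $\delta_m(f)<1$ have total degree at most $4$, and that each of their fibres is split by a quadratic extension of $k(m)$. If some smooth fibre over a $k$-point is everywhere locally soluble, then \eqref{eq:conj} holds.
\end{theorem}

\begin{remark}[The closest earlier work]
In rank $4$ the discriminant of a fibre has size $B^4$, whereas lattice point methods control its divisors only up to size $B^2$, see Daniel \cite{Daniel}. This is exactly the point at which the half-dimensional lower bound sieve degenerates. Leung and Pandey \cite{LP} recently passed this barrier for the sum of the divisor function over $x^4+y^4$. They write that their result should give the lower bound in Serre's problem for that form, in answer to a question of Loughran, and they announce future work on other quartic forms. As far as we know, neither has appeared.

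We share two ingredients with \cite{LP}: the passage to two quadratic equations in eight variables, and the binary cubic forms that appear after Poisson summation. Their proof uses the two-dimensional delta method of Li, Rydin Myerson and Vishe \cite{LRV} and Rankin--Selberg $L$-functions. Ours uses a version of Jutila's circle method \cite{Jutila} with factorable moduli, a device we learnt from Munshi \cite{Munshi}, together with a mean square bound on the minor arcs. It needs no automorphic input and applies to every quartic \'etale algebra over every number field.
\end{remark}

\begin{remark}[What remains open]
We obtain the order of magnitude and not an asymptotic formula. The method does not reach rank $5$, nor splitting fields of degree greater than $2$.
\end{remark}

\subsection{The Brauer--Manin obstruction}
Colliot-Th\'el\`ene conjectured that $X(k)$ is dense in the Brauer--Manin set $X(\mathbf A_k)^{\Br(X)}$ for every smooth projective rationally connected variety $X$. The fibration method aims to deduce this property from the same property of the fibres. Harpaz, Wei and Wittenberg \cite{HWW} achieved this over all number fields in rank at most $2$, and in rank $3$ when the fibres are split by quadratic extensions, with one exception allowed over a rational point. Other unconditional cases restrict the degrees of the points with non-split fibres, see \cite{HW,BS,AW}. Our counting theorem gives rank $4$.

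\begin{theorem}\label{thm:fib}
Let $f:X\to\PP^1_k$ be a fibration of rank at most $4$ over a number field, with rationally connected geometric generic fibre. Assume that every non-split fibre $X_m$ is split by a quadratic extension of $k(m)$. If $X_t(k)$ is dense in $X_t(\mathbf A_k)^{\Br(X_t)}$ for all but finitely many $t\in\PP^1(k)$, then $X(k)$ is dense in $X(\mathbf A_k)^{\Br(X)}$.
\end{theorem}

The counting theorem is proved in \S\ref{s:count}. We deduce Theorems \ref{thm:conic} and \ref{thm:LS} in \S\ref{s:sieve}, and Theorem \ref{thm:fib} in \S\ref{s:fib}.

\section{Two quadrics in eight variables}\label{s:count}

\subsection{Setting up the count}
Let $d=[k:\Q]$. Write $\oo$ for the ring of integers of $k$, $\mathfrak D$ for its different, and $d_k=\N\mathfrak D$. The symbol $\N$ denotes the absolute norm of an ideal, or of the ideal generated by an element. For an \'etale $\Q$-algebra $E$ we put $E_\infty=E\otimes\mathbb R$, and $|x|$ is the largest modulus of a conjugate of $x\in E_\infty$. We write $\E$ for the average over a finite set, or for the mean value of a periodic function.

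Fix a monic separable polynomial $F\in\oo[t]$ of degree $4$ and put
\[
R=\oo[t]/(F)=\oo[\theta],\qquad A=k[\theta]=K_1\times\dots\times K_r,
\]
where the $K_i$ are fields. Let $\cO$ be the maximal order of $A$. Fix $a\in R$ whose image in each $K_i$ is a non-square, and put
\[
L=A[\sqrt a]=L_1\times\dots\times L_r,\qquad \cR=R[\sqrt a],\qquad n(u+v\sqrt a)=u^2-av^2.
\]
Finally, let $\Lambda=\oo+\oo\theta$ and $V=k+k\theta$.

Let $\tau:A\to k$ be the coefficient of $\theta^3$. By Euler's lemma, $\tau(x)=\Tr_{A/k}(x/F'(\theta))$ and $R=\{x\in A:\tau(xR)\subset\oo\}$. The map
\[
\varpi:A\to k^2,\qquad \varpi(x)=(\tau(x),\tau(\theta x)),
\]
has kernel $V$ and sends $R$ onto $\oo^2$. Put $\psi(x)=\exp(2\pi i\Tr_{k/\Q}\tau(x))$ for $x\in A_\infty$. The lattice dual to $R$ under $\psi(xy)$ is $R^\vee=\mathfrak D^{-1}R$. We normalise Haar measures so that $L_\infty/\cR$ and $\TT=V_\infty/\Lambda$ have measure $1$.

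\begin{definition}
Fix a sequence of constants $C_j$. A triple $(c,\phi,w)$ has \emph{size} $T\geq1$ if:
\begin{itemize}
\item $c\in R\cap A^\times$ and $|c|\leq T$;
\item $\phi:\cR\to\mathbb C$ is bounded by $1$ and is periodic modulo a positive integer $M\leq T$;
\item $w:L_\infty\to\mathbb C$ is smooth and supported in $|\xi|\leq T$, and its derivatives of order $j\geq0$ are bounded by $C_jT^j$.
\end{itemize}
\end{definition}

For $\gamma\in V/\Lambda$ and $\beta\in V_\infty$ put
\[
G(\gamma)=\E_{\xi\in\cR}\,\phi(\xi)\psi(\gamma cn(\xi)),\qquad J(\beta)=\int_{L_\infty}w(\xi)\psi(\beta cn(\xi))\,d\xi.
\]
Let $\mathfrak S=\sum_{\gamma\in V/\Lambda}G(\gamma)$ and $\mathfrak J=\int_{V_\infty}J(\beta)\,d\beta$.

\begin{theorem}\label{thm:count}
The series $\mathfrak S$ and the integral $\mathfrak J$ converge absolutely. There is a constant $C$, depending only on $d$, such that for all $P\geq1$ and all triples of size $T$,
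\[
\sum_{\xi\in\cR,\ cn(\xi)\in V}\phi(\xi)w(\xi/P)=\mathfrak S\mathfrak JP^{4d}+O(T^CP^{4d-1/50}).
\]
The implied constant depends only on $k$, $F$, $a$ and the $C_j$.
\end{theorem}

By orthogonality the left side equals $\int_\TT S(\alpha)\,d\alpha$, where
\[
S(\alpha)=\sum_{\xi\in\cR}\phi(\xi)w(\xi/P)\psi(\alpha cn(\xi)).
\]
A typical value of $S$ has size $P^{4d}$, which is also the size of the main term. We therefore need cancellation in the integral over the minor arcs.

The constant $C$ may change from line to line. We write $U\lsim U'$ if $U\ll_\epsilon T^CP^\epsilon U'$ for every $\epsilon>0$. Lemmas \ref{lem:den} and \ref{lem:weyl}(i)--(ii) below give absolute convergence and $\mathfrak S,\mathfrak J\ll T^C$. After enlarging $C$, we may therefore assume that $P$ is large and that $T\leq P^{\epsilon_0}$ for a sufficiently small $\epsilon_0=\epsilon_0(d)>0$.

The letters $\iota$ and $\sigma$ run over the homomorphisms $k\to\mathbb C$ and $A\to\mathbb C$. There are four $\sigma$ above each $\iota$. For $\beta\in A_\infty$ put $\langle\beta\rangle=\prod_\sigma(1+|\sigma\beta|)$, and let $\langle\beta\rangle_i$ be the product over those $\sigma$ that factor through $K_i$. For $\beta=x+y\theta\in V_\infty$ put $|\beta|_\iota=\max\{|\iota x|,|\iota y|\}$. Any two of the four numbers $\sigma\beta$ above $\iota$ determine $\iota x$ and $\iota y$. Hence at least three of them are $\gg|\beta|_\iota$, and for $\beta\in V_\infty$ and $Y\geq0$,
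\begin{equation}\label{eq:bracket}
\langle\beta\rangle\gg\prod_\iota(1+|\beta|_\iota)^3,\qquad\int_{\beta\in V_\infty,\ |\beta|\geq Y}\frac{d\beta}{\langle\beta\rangle}\ll\frac1{1+Y}.
\end{equation}

We use two standard consequences of the theorems of Minkowski and Dirichlet.
\begin{itemize}
\item[(G1)] A non-zero ideal $\mathfrak a\subset\oo$ contains an element all of whose conjugates have modulus $\asymp\N\mathfrak a^{1/d}$. If $\mathfrak a$ is principal, this element can be taken to be a generator.
\item[(G2)] Let $U_\iota=U_{\bar\iota}>0$ and $U=\prod_\iota U_\iota$. There are $O(U)$ non-zero $x\in\oo$ with $|\iota x|\leq U_\iota$ for all $\iota$, and $O(U^2)$ non-zero $\nu\in\Lambda$ with $|\nu|_\iota\leq U_\iota$ for all $\iota$. There are none if $U<1$.
\end{itemize}

For $\xi=u+v\sqrt a$ and $\eta=u'+v'\sqrt a$ put $[\xi,\eta]=uu'+vv'$, and let $\widehat w(\eta)=\int w(\xi)\psi(-[\xi,\eta])\,d\xi$. The dual of $\cR$ is $\cR^\vee=\mathfrak D^{-1}\cR$. If $\Phi$ is periodic modulo $s\in\oo\setminus\{0\}$, Poisson summation gives
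\begin{equation}\label{eq:poisson}
\sum_{\xi\in\cR}\Phi(\xi)w(\xi/P)=P^{8d}\sum_{\eta\in\cR^\vee}\widehat w(P\eta/s)\,\E_{\xi\in\cR}\,\Phi(\xi)\psi([\xi,\eta]/s).
\end{equation}

\subsection{Bounding the exponential sums}
For $\gamma\in A$ let $\dd(\gamma)=\{x\in\cO:x\gamma\in\cO\}$, with components $\dd_i(\gamma)$. For $\gamma\in V$ let $\rr(\gamma)=\{x\in\oo:x\gamma\in\Lambda\}$.

\begin{lemma}\label{lem:den}
If $\gamma\in V$, $\rr=\rr(\gamma)$ and $t\in\rr$, then
\begin{equation}\label{eq:den1}
\N\dd(\gamma)\gg\frac{\N\rr^4}{\N(\rr+N_{A/k}(t\gamma)\oo)}\geq\N\rr^3.
\end{equation}
For every non-zero ideal $\rr\subset\oo$,
\begin{equation}\label{eq:den2}
\sum_{\gamma\in V/\Lambda,\ \rr(\gamma)=\rr}\frac1{\N\dd(\gamma)}\ll_\epsilon\N\rr^{-2+\epsilon}.
\end{equation}
If $\rr=\p^j$ with $j\geq1$, the sum is $O(j\N\p^{-2j})$.
\end{lemma}

\begin{proof}
Let $\p^j$ exactly divide $\rr$, with $j\geq1$. Let $\pi$ be a uniformiser, $v$ the valuation on $\overline{k_\p}$ with $v(\pi)=1$, and $\theta_1,\dots,\theta_4$ the roots of $F$. Write $\gamma=(x+y\theta)/\pi^j$, where $x,y\in\oo_\p$ are not both in $\p$, and put $v_l=\min\{j,v(x+y\theta_l)\}$. The contribution of $\p$ to $\N\dd(\gamma)$ is $\N\p^{4j-\sum v_l}$.

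Let $e_\p=\max_{l\neq l'}v(\theta_l-\theta_{l'})$, which vanishes for almost all $\p$. If two of the $v_l$ exceeded $e_\p$, then $y$ and $x$ would both lie in $\p$. Hence $\sum v_l\leq3e_\p+\max v_l$. Since $\max v_l\leq\min\{j,v(N_{A/k}(t\gamma))\}$, we obtain \eqref{eq:den1}.

For $0\leq s\leq j$, at most $\N\p^{2j-s}$ pairs $(x,y)$ modulo $\p^j$ have $v_l\geq s$. Also $12v_l\in\Z$. So for $\rr=\p^j$ the sum in \eqref{eq:den2} is at most $4(12j+1)\N\p^{3e_\p-2j}$. The sum is multiplicative in $\rr$, which completes the proof.
\end{proof}

\begin{lemma}\label{lem:weyl}
\leavevmode
\begin{itemize}
\item[(i)] We have $G(\gamma)\ll T^C/\N\dd(\gamma)$. If $\phi=1$ and $\rr(\gamma)$ is coprime to $2d_kN_{A/k}(acF'(\theta))$, then $|G(\gamma)|\leq1/\N\dd(\gamma)$.
\item[(ii)] We have $J(\beta)\ll T^C/\langle\beta\rangle$.
\item[(iii)] For every $\alpha\in V_\infty$ there is $\gamma=\gamma(\alpha)\in A$ such that the numbers
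\[
\cH_i=\N\dd_i(\gamma)\langle P^2(\alpha-\gamma)\rangle_i,\qquad\cH=\cH_1\cdots\cH_r
\]
satisfy $\cH_i\ll P^{[K_i:\Q]}$ and $S(\alpha)\lsim P^{8d}/\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
In each case we square and use the identity
\[
n(\xi+h)-n(\xi)=n(h)+2(h_1u-ah_2v),\qquad h=h_1+h_2\sqrt a,\quad\xi=u+v\sqrt a.
\]
In (i) and (iii) we first restrict $\xi$ to one of the $M^{8d}$ classes modulo $M$. The map
\[
h\mapsto(h',h'')=2Md_kc\,(h_1,ah_2)
\]
embeds $\cR$ in $\cO^2$ with index $O(T^C)$.

(i) The mean over $\xi$ vanishes unless $2M\gamma ch_1$ and $2M\gamma cah_2$ lie in $R^\vee$. This forces $h',h''\in\dd(\gamma)$, and such $h$ have density $O(T^C\N\dd(\gamma)^{-2})$. Under the extra hypothesis we take $M=1$. The embedding is then an isomorphism at the primes dividing $\rr(\gamma)$, so the density is at most $\N\dd(\gamma)^{-2}$.

(ii) For every $j$, integration by parts gives
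\[
|J(\beta)|^2\ll_jT^{8d}\int_{|h|\leq2T}\big(1+|\beta ch_1|/T+|\beta cah_2|/T\big)^{-j}\,dh.
\]
All conjugates of $c$ are $\gg T^{-4d}$. Taking $j$ large and integrating place by place gives $O(T^C\langle\beta\rangle^{-2})$.

(iii) Let $n_i=[K_i:\Q]$ and consider the lattice
\[
\Gamma_i=\{(h/P,\,P(h\alpha_i-g)):h,g\in\cO_{K_i}\}\subset K_{i,\infty}^2.
\]
Its covolume is independent of $\alpha$ and $P$, and it is stable under $\cO_{K_i}$. So its first $n_i$ successive minima are comparable to each other, as are its last $n_i$. Let $\lambda_i$ be the first minimum. By Minkowski's second theorem, $\lambda_i\ll1$ and the last $n_i$ minima are $\asymp1/\lambda_i$. Hence $\Gamma_i$ has $O(Z^{2n_i}\lambda_i^{-n_i})$ points of size at most $Z$, for $Z\geq1$.

After squaring $S(\alpha)$, the inner sum over $\xi$ is $\lsim P^{8d}$. By Poisson summation it is negligible unless $2M\alpha ch_1$ and $2M\alpha cah_2$ lie within $T^CP^{\epsilon-1}$ of $R^\vee$. In that case $h'$ and $h''$ each give a point of $\prod_i\Gamma_i$ of size $O(T^CP^\epsilon)$. Therefore
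\[
S(\alpha)\lsim P^{4d}\prod_i\lambda_i^{-n_i}.
\]
Let $(h,g)$ give a shortest vector of $\Gamma_i$. Then $h\neq0$, since $P$ is large. Put $\gamma_i=g/h$. As $h\in\dd_i(\gamma)$,
\[
\cH_i\leq\prod_{\sigma:K_i\to\mathbb C}\big(|\sigma h|+P^2|\sigma(h\alpha_i-g)|\big)\leq(2\lambda_iP)^{n_i}.
\]
Both assertions follow.
\end{proof}

We choose $\gamma(\alpha)$ measurably, with $\gamma(\alpha+\nu)=\gamma(\alpha)+\nu$ for $\nu\in\Lambda$.

\subsection{Dissecting the torus}
We divide $\TT$ into three sets.
\begin{itemize}
\item $\mathfrak M$ consists of the points $\gamma+\beta$ with $\gamma\in V$, $\N\rr(\gamma)\leq P^{d/10}$ and $|\beta|\leq P^{-19/10}$.
\item $\mathfrak N$ consists of the $\alpha\notin\mathfrak M$ for which $\gamma(\alpha)\in V$ and $\N\rr(\gamma(\alpha))\leq P^d$.
\item $\mathfrak m$ is the rest.
\end{itemize}
If $\gamma,\gamma'\in V$ are distinct, then $\gamma-\gamma'$ has a non-zero coordinate in $(\rr(\gamma)\rr(\gamma'))^{-1}$. Hence
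\begin{equation}\label{eq:sep}
|\gamma-\gamma'|\gg\N(\rr(\gamma)\rr(\gamma'))^{-1/d}.
\end{equation}
In particular the arcs that make up $\mathfrak M$ are disjoint.

\begin{lemma}\label{lem:major}
We have $\int_{\mathfrak M}S-\mathfrak S\mathfrak JP^{4d}\lsim P^{4d-1/10}$ and $\int_{\mathfrak N}|S|\lsim P^{4d-1/10}$.
\end{lemma}

\begin{proof}
Let $\gamma+\beta\in\mathfrak M$. By (G1), the function $\phi(\xi)\psi(\gamma cn(\xi))$ has a period $s\in\oo$ with $|s|\ll TP^{1/10}$. The derivatives of order $j$ of $w(\xi)\psi(P^2\beta cn(\xi))$ are $O_j((T^2P^{1/10})^j)$. So the terms $\eta\neq0$ in \eqref{eq:poisson} are negligible, and
\[
S(\gamma+\beta)=P^{8d}G(\gamma)J(P^2\beta)+O(1).
\]
By Lemma \ref{lem:weyl}, both quantities in the statement are therefore
\[
\lsim1+P^{4d}\sum_{\gamma\in V/\Lambda}\frac1{\N\dd(\gamma)}\int\frac{d\beta}{\langle\beta\rangle},
\]
where the sum and the integral are restricted to pairs with $\N\rr(\gamma)>P^{d/10}$ or $|\beta|>P^{1/10}$. Now use \eqref{eq:bracket} and \eqref{eq:den2}.
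\end{proof}

The next lemma gives square-root cancellation on $\mathfrak m$, in mean square.

\begin{lemma}\label{lem:minor}
We have $\int_{\mathfrak m}|S|^2\lsim P^{8d}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:weyl}(iii) it suffices to show that $\int_{\mathfrak m}\cH^{-2}\lsim P^{-8d}$. Write $\gamma=\gamma(\alpha)$. By Lemma \ref{lem:den}, the $\alpha\in\mathfrak m$ with $\gamma\in V$ contribute
\[
\ll P^{-4d}\sum_{\N\rr>P^d}\N\rr^{-5+\epsilon}\lsim P^{-8d}.
\]

Assume from now on that $\gamma\notin V$. Restrict to one of the $(\log P)^{O(1)}$ dyadic ranges
\[
\N\dd_i(\gamma)\asymp D_i,\qquad1+P^2|\sigma(\alpha-\gamma)|\asymp Y_\sigma.
\]
Put $D=\prod D_i$ and $\cY=\prod Y_\sigma$, so that $\cH\asymp D\cY$. We must show that the set of such $\alpha$ has measure
\begin{equation}\label{eq:goal}
\lsim(D\cY)^2P^{-8d}.
\end{equation}
Among the four $Y_\sigma$ above $\iota$, let $Y'_\iota$ be the second smallest and $Y''_\iota$ the largest. Put $\cY'=\prod Y'_\iota$ and $\cY''=\prod Y''_\iota$. Then $\cY'^2\cY''\leq\cY$. Two conjugates determine an element of $V_\infty$ above $\iota$, so each class of $\gamma$ modulo $\Lambda$ accounts for a set of measure $O(\cY'^2P^{-4d})$. It remains to count these classes.

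\emph{Step 1: a short vector in the denominator.} Let $\dd=\dd(\gamma)$. The $\oo$-lattice $\varpi(\dd^{-1})$ contains $\oo^2$. The determinants of pairs of its elements generate a fractional ideal $\mathfrak b^{-1}$, where $\mathfrak b$ is integral and $\N\mathfrak b=[\varpi(\dd^{-1}):\oo^2]$. The exact sequence
\[
0\to(\dd^{-1}\cap V)/\Lambda\to\dd^{-1}/R\to\varpi(\dd^{-1})/\oo^2\to0
\]
shows that $\N\mathfrak b\ll D$, and that $\dd$ and $\varpi(\gamma)$ determine $\gamma$ modulo $\Lambda$ up to $O(D/\N\mathfrak b)$ possibilities. Restrict further to a dyadic range $\N\mathfrak b\asymp E$. For each $\dd$ fix a non-zero $b\in\mathfrak b$ with $|b|\ll E^{1/d}$, and put
\[
\nu=b\big(\tau(\theta\gamma)-\tau(\gamma)\theta\big)\in V\setminus\{0\}.
\]
For every $x\in\dd^{-1}$ we have
\[
\tau(\nu x)=b\big(\tau(\theta\gamma)\tau(x)-\tau(\gamma)\tau(\theta x)\big)\in\oo.
\]
As $\dd^{-1}$ is an $R$-module, this gives $\nu\dd^{-1}\subset R$. Thus $\nu\in\Lambda\cap\dd$. Also $\tau(\nu\gamma)=0$. Since $\varpi(\gamma)=\varpi(\gamma-\alpha)$, we have
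\[
|\nu|_\iota\ll E^{1/d}Y''_\iota P^{-2}.
\]
The pair $(\dd,\nu)$ determines $\varpi(\gamma)$. Put $U=E\cY''P^{-2d}$.

\emph{Step 2: $\nu$ is invertible in $A$.} By (G2) there are $O(U^2)$ choices for $\nu$. By the divisor bound there are then $\lsim1$ choices for $\dd$. The measure is
\[
\lsim\frac DE\,U^2\,\cY'^2P^{-4d}\ll D^2(\cY'\cY'')^2P^{-8d},
\]
which gives \eqref{eq:goal}.

\emph{Step 3: $\nu$ is a zero divisor.} Then $K_i=k$ for some $i$, and $\nu$ is a multiple of $\theta-\theta_i$, where $\theta_i\in\oo$ is the $i$-th component of $\theta$. The other components of $\nu$ are non-zero. There are $O(U)$ choices for $\nu$, and then $\lsim D_i$ choices for $\dd$. The measure is
\[
\lsim\frac DE\,UD_i\,\cY'^2P^{-4d}\ll DD_i\cY P^{-6d}.
\]
Since $D\cY/D_i\gg\cH/\cH_i$, the bound \eqref{eq:goal} will follow once we prove
\begin{equation}\label{eq:semi}
\cH/\cH_i\gg P^{2d}.
\end{equation}

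Let $e_i$ be the idempotent of $K_i$. It does not lie in $V$, so the hyperplane $\{x:\tau(\nu x)=0\}$ equals $V\oplus ke_i$. Thus $\gamma=\gamma'+te_i$ with $\gamma'\in V$ and $t\in k^\times$. Put $\rr=\rr(\gamma')$, so that $t\in(\rr\dd_i)^{-1}$. Let $Y^*_\iota$ be the median of the three $Y_\sigma$ above $\iota$ that do not belong to $K_i$, and put $\cY^*=\prod Y^*_\iota$. The element $\alpha-\gamma'$ of $V_\infty$ has two conjugates above $\iota$ of size $O(Y_\iota^*P^{-2})$, so all four have this size. Writing $t=(\alpha-\gamma')_i-(\alpha-\gamma)_i$, we get
\[
1\leq\N\rr\,\N\dd_i\,|N_{k/\Q}(t)|\ll P^{-2d}\cH_i\,\N\rr\,\cY^*\ll P^{-d}\,\N\rr\,\cY^*.
\]
On the other hand, $\dd_i(\gamma')$ divides $\rr$, so \eqref{eq:den1} gives
\[
\prod_{j\neq i}\N\dd_j(\gamma)=\prod_{j\neq i}\N\dd_j(\gamma')\gg\N\rr^2.
\]
Hence $\cH/\cH_i\gg(\N\rr\,\cY^*)^2\gg P^{2d}$, which is \eqref{eq:semi}.
\end{proof}

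\subsection{Replacing the Haar measure}
Following Jutila, we approximate the Haar measure on $\TT$ by a measure concentrated near fractions with convenient denominators. Put
\[
Q_1=P^{3/20},\qquad Q_2=P^{6/5},\qquad Q=Q_1Q_2=P^{27/20}.
\]
For $l=1,2$ let $\cP_l$ contain one generator, chosen as in (G1), of each principal prime ideal of $\oo$ with norm in $(Q_l^d,2Q_l^d]$. The prime ideal theorem gives $\#\cP_l\asymp Q_l^d/\log P$. As $T\leq P^{\epsilon_0}$, none of these primes divides $2Md_kN_{A/k}(acF'(\theta))$.

Let $\cA_q$ be the set of $g\in\Lambda/q\Lambda$ that are invertible in $R/qR$. If $\pi$ is one of our primes, $\cA_\pi$ is the complement of the origin and of at most four lines. These lines are $x=-\rho y$, where $g=x+y\theta$ and $\rho$ is a root of $F$ modulo $\pi$. For $q=\pi_1\pi_2$ with $\pi_l\in\cP_l$, the relation $g/q=g_1/\pi_1+g_2/\pi_2$ identifies $\cA_q$ with $\cA_{\pi_1}\times\cA_{\pi_2}$.

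Fix a smooth function $\omega\geq0$ on $V_\infty$, supported in $|\beta|\leq1$ and with integral $1$. Define a smooth function $I\geq0$ on $\TT$ by requiring that, for all $\Phi$,
\begin{equation}\label{eq:I}
\int_\TT\Phi I=\E_{\pi_1\in\cP_1}\E_{\pi_2\in\cP_2}\E_{g\in\cA_q}\int_{V_\infty}\omega(\beta)\,\Phi\Big(\frac gq+\frac\beta{P^2}\Big)\,d\beta.
\end{equation}
We have $\rr(g/q)=q\oo$. By \eqref{eq:sep}, the distance from $g/q$ to a centre of an arc of $\mathfrak M$ is $\gg P^{-29/20}$. Hence
\begin{equation}\label{eq:vanish}
I=0\quad\text{on }\mathfrak M.
\end{equation}

\begin{lemma}\label{lem:jutila}
We have $\int_\TT|I-1|^2\lsim P^{-d/20}$.
\end{lemma}

\begin{proof}
The characters of $\TT$ are $x+y\theta\mapsto\exp(2\pi i\Tr_{k/\Q}(n_1x+n_2y))$ with $\mathbf n\in(\mathfrak D^{-1})^2$. The Fourier coefficient of $I$ at $\mathbf n$ is
\[
\widehat\omega(\mathbf n/P^2)\prod_{l=1}^2\E_{\pi\in\cP_l}\rho_\pi(\mathbf n),
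\]
where $\rho_\pi(\mathbf n)$ is the mean of the conjugate character over the points $g/\pi$ with $g\in\cA_\pi$. The coefficient at $\mathbf 0$ is $1$, and the range $|\mathbf n|>P^{2+\epsilon}$ is negligible. Put $F^*(\mathbf n)=N_{A/k}(n_2-n_1\theta)$. Summing over the whole plane and subtracting the excluded lines gives
\[
\rho_\pi(\mathbf n)\ll\one_{\pi\mid\mathbf n}+\frac{\one_{\pi\mid F^*(\mathbf n)}}{\N\pi}+\frac1{\N\pi^2}.
\]
A non-zero element of size $P^{O(1)}$ with bounded denominator has $O(1)$ prime factors in $\cP_l$. So if $F^*(\mathbf n)\neq0$, then
\[
|\E_{\pi\in\cP_l}\rho_\pi(\mathbf n)|^2\lsim Q_l^{-2d}\sum_{\pi\in\cP_l}\one_{\pi\mid\mathbf n}+Q_l^{-4d}.
\]
For $s\in\{1,\pi_1,\pi_2,\pi_1\pi_2\}$, the number of non-zero $\mathbf n$ in our range that are divisible by $s$ is $\lsim P^{4d}/\N s^2$. By Parseval's identity, these $\mathbf n$ contribute $\lsim P^{4d}Q^{-3d}=P^{-d/20}$.

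There are $\lsim P^{2d}$ non-zero $\mathbf n$ with $F^*(\mathbf n)=0$, and each has Fourier coefficient $\lsim Q^{-d}$. They contribute $\lsim P^{2d}Q^{-2d}=P^{-7d/10}$.
\end{proof}

\begin{lemma}\label{lem:N}
We have $\int_{\mathfrak N}|S|I\lsim P^{4d-d/5}$.
\end{lemma}

\begin{proof}
In \eqref{eq:I} we fix $\pi_1,\pi_2,g_1,\beta$ and average over $g_2$. Suppose that $\alpha=g/q+\beta/P^2$ lies in $\mathfrak N$, and let $\gamma=\gamma(\alpha)$. Put
\[
\gamma_1=g_1/\pi_1-\gamma,\qquad\zeta=\pi_2(g/q-\gamma)=g_2+\pi_2\gamma_1\in V.
\]
We have $\N\rr(\gamma_1)\leq2P^dQ_1^d<\N\pi_2$, so $\gamma_1$ is integral at $\pi_2$. Hence $\zeta\equiv g_2$ modulo $\pi_2$. In particular $\zeta\in A^\times$, and $\zeta$ determines the class of $g_2$. Moreover $\dd(\zeta)=\dd(\gamma_1)$ divides $\pi_1\dd(\gamma)$, and $\langle P^2(\alpha-\gamma)\rangle\asymp\langle Z\zeta\rangle$ with $Z=P^2/Q_2$. By Lemma \ref{lem:weyl}(iii), the average over $g_2$ is
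\begin{equation}\label{eq:zeta}
\lsim P^{8d}Q_1^{4d}Q_2^{-2d}\sum_\zeta\frac1{\N\dd(\zeta)\langle Z\zeta\rangle}.
\end{equation}
Here $\zeta$ runs over the elements of $V\cap A^\times$ for which $|\zeta|$ and $\N\rr(\zeta)$ are at most $P^{O(1)}$.

Restrict to dyadic ranges $\N\rr(\zeta)\asymp E$ and $1+Z|\zeta|_\iota\asymp Y_\iota$, and put $\cY=\prod Y_\iota$. By \eqref{eq:bracket}, $\langle Z\zeta\rangle\gg\cY^3$. For each $\rr$ fix $t\in\rr$ as in (G1). Then $\zeta$ is determined by $\rr=\rr(\zeta)$ and $\nu=t\zeta\in\Lambda\cap A^\times$, and $|\nu|_\iota\ll E^{1/d}Y_\iota/Z$. Put $U=E\cY Z^{-d}$. By (G2) there are no such $\nu$ unless $U\gg1$, and in that case their number is $\ll U^2\ll U^3$. For each $\nu$, the estimate \eqref{eq:den1} and the divisor bound show that the sum of $1/\N\dd(\zeta)$ over $\rr$ is
\[
\ll E^{-4}\sum_{\N\rr\asymp E}\N(\rr+N_{A/k}(\nu)\oo)\lsim E^{-3}.
\]
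So the sum in \eqref{eq:zeta} is $\lsim Z^{-3d}$. This gives the bound $P^{2d}Q_1^{4d}Q_2^d=P^{19d/5}$.
\end{proof}

\subsection{Averaging over the moduli}
For $\pi\in\cP_1\cup\cP_2$ and $\eta=u'+v'\sqrt a\in\cR^\vee$ define
\[
E_\pi(\eta)=\E_{g\in\cA_\pi}\E_{\xi\in\cR/\pi\cR}\,\psi\Big(\frac{gcn(\xi)+[\xi,\eta]}\pi\Big),\qquad n^*(\eta)=au'^2-v'^2.
\]
As $\pi$ is coprime to $\mathfrak D$, we may reduce $\eta$ modulo $\pi$ to an element of $\cR/\pi\cR$.

\begin{lemma}\label{lem:local}
We have $E_\pi(\eta)\ll\N\pi^{-4}$. If $n^*(\eta)\neq0$ in $R/\pi R$, then $E_\pi(\eta)\ll\N\pi^{-5}$. Furthermore,
\[
\E_\eta E_\pi(\eta)=\N\pi^{-8},\qquad\E_\eta|E_\pi(\eta)|^2\ll\N\pi^{-10}.
\]
\end{lemma}

\begin{proof}
Let $\mathbb F=\oo/\pi\oo$. We have $\psi(x/\pi)=\chi(\tau(x))$ for a non-trivial additive character $\chi$ of $\mathbb F$. The quadratic form $\tau(gcn(\xi))$ on $\mathbb F^8$ is non-degenerate. Completing the square shows that the mean over $\xi$ equals
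\[
\epsilon(g)\,\N\pi^{-4}\chi(-\tau(z/g)),\qquad z=n^*(\eta)/(4ac),\qquad|\epsilon(g)|=1.
\]
Since the number of variables is even, $\epsilon(sg)=\epsilon(g)$ for $s\in\mathbb F^\times$. Averaging over $s$ therefore saves a factor $\N\pi-1$, unless $\tau(z/g)=0$.

Let $\theta_l$ and $z_l$ be the images of $\theta$ and $z$ under the four $\mathbb F$-homomorphisms $R/\pi R\to\overline{\mathbb F}$. For $g=x+y\theta$,
\[
N_{A/k}(g)\,\tau(z/g)=\sum_{l=1}^4\frac{z_l}{F'(\theta_l)}\prod_{l'\neq l}(x+y\theta_{l'}).
\]
If $z_l\neq0$, this binary cubic form does not vanish at $(-\theta_l,1)$. So for $z\neq0$ it vanishes on at most three lines, and $E_\pi(\eta)\ll\N\pi^{-5}$.

The $\eta$ with $n^*(\eta)=0$ in $R/\pi R$ have density $O(\N\pi^{-4})$, which gives the mean square bound. Only $\xi=0$ survives the average over $\eta$, which gives the mean value.
\end{proof}

\begin{lemma}\label{lem:poisson}
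We have $\int_\TT SI\lsim P^{4d-d/40}$.
\end{lemma}

\begin{proof}
Fix $\beta$ and $\pi_2$ in \eqref{eq:I}, and put $w_\beta(\xi)=w(\xi)\psi(\beta cn(\xi))$. This function is supported in $|\xi|\leq T$, and its derivatives of order $j$ are $O_j(T^{2j})$. Apply \eqref{eq:poisson} with $s=Mq$, and write $\xi=q\xi_0+M\pi_2\xi_1+M\pi_1\xi_2$ by the Chinese remainder theorem. The sets $\cA_\pi$ are stable under multiplication by non-zero scalars, so we obtain
\begin{equation}\label{eq:dual}
\E_{\pi_1}\E_g\,S\Big(\frac gq+\frac\beta{P^2}\Big)=P^{8d}\sum_{\eta\in\cR^\vee}E_{\pi_2}(\eta)\Theta(\eta),
\end{equation}
where
\[
\Theta(\eta)=\E_{\pi_1\in\cP_1}\kappa_q(\eta)E_{\pi_1}(\eta)\,\widehat{w_\beta}\Big(\frac{P\eta}{Mq}\Big),\qquad\kappa_q(\eta)=\E_{\xi\in\cR}\,\phi(q\xi)\psi([\xi,\eta]/M).
\]
The function $\kappa_q$ is bounded by $1$ and is periodic modulo $M$.

The term $\eta=0$ contributes $\lsim P^{8d}Q^{-4d}=P^{13d/5}$. The terms with $|\eta|>T^CP^\epsilon Q/P$ are negligible. For the remaining $\eta$, the element $d_k^2n^*(\eta)$ of $R$ is non-zero, because $a$ is a non-square in every $K_i$. Its size is $\lsim(Q/P)^2=P^{7/10}$, whereas the non-zero elements of $\pi_2R$ have size $\gg P^{6/5}$. Hence $E_{\pi_2}(\eta)\ll Q_2^{-5d}$. By Cauchy's inequality these terms contribute
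\begin{equation}\label{eq:CS}
\lsim P^{8d}Q_2^{-5d}(Q/P)^{4d}\Big(\sum_{\eta\in\cR^\vee}|\Theta(\eta)|^2\Big)^{1/2}.
\end{equation}

Open the square. For $\pi_1,\pi_1'\in\cP_1$, with $q'=\pi_1'\pi_2$, we must sum the function $\kappa_q\overline{\kappa_{q'}}E_{\pi_1}\overline{E_{\pi_1'}}$, which is periodic modulo $M\pi_1\pi_1'$, against the weight
\[
\widehat{w_\beta}(P\eta/Mq)\,\overline{\widehat{w_\beta}(P\eta/Mq')}.
\]
The $L^1$-norm of this weight is $\lsim(Q/P)^{8d}$. Its Fourier transform is supported in $|\xi|\ll TP/Q=TP^{-7/20}$. The non-zero elements of $(M\pi_1\pi_1')^{-1}\cR$ have size $\gg T^{-1}P^{-6/20}$. So only the zero frequency survives Poisson summation in $\eta$.

By Lemma \ref{lem:local} and the Chinese remainder theorem, the mean value of the periodic function is $O(Q_1^{-16d})$ if $\pi_1\neq\pi_1'$, and $O(Q_1^{-10d})$ if $\pi_1=\pi_1'$. Therefore
\[
\sum_\eta|\Theta(\eta)|^2\lsim(Q/P)^{8d}Q_1^{-11d}.
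\]
Thus \eqref{eq:CS} is $\lsim Q^{3d}Q_1^{-d/2}=P^{4d-d/40}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
By \eqref{eq:vanish},
\[
\int_\TT S=\int_{\mathfrak M}S+\int_{\mathfrak N}S+\int_{\mathfrak m}S(1-I)+\int_\TT SI-\int_{\mathfrak N}SI.
\]
Lemma \ref{lem:major} treats the first two terms. The third is $\lsim P^{4d-d/40}$ by Cauchy's inequality and Lemmas \ref{lem:minor} and \ref{lem:jutila}. The last two are bounded by Lemmas \ref{lem:poisson} and \ref{lem:N}. The total error is $\lsim P^{4d-1/40}$.\qed

\section{The proof of Theorems \ref{thm:conic} and \ref{thm:LS}}\label{s:sieve}

We count elements $x+y\theta=\mu n(\xi)$, where $\mu$ is small and composed of primes that cause no local obstruction, while $\xi$ has no small prime factors. Sieving a representation function in order to count the represented numbers is an idea that goes back to Hooley \cite{Hooley}. It was used for Serre's problem in \cite{Sofos16}.

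\subsection{Sieving the solutions}\label{ss:sieve}
Keep the notation of \S\ref{s:count}. A subscript $\p$ denotes completion at a prime $\p$ of $k$. We fix the following data, on which all implied constants may depend.
\begin{itemize}
\item An element $b\in R\cap A^\times$. Let $W^0$ be the $k$-variety of invertible $\xi\in L$ with $bn(\xi)\in V$.
\item A finite set $\cS$ of primes of $k$. It contains the divisors of $2d_kN_{A/k}(abF'(\theta))$ and all primes whose norm is below a sufficiently large constant. Outside $\cS$, the algebras $R_\p$ and $\cR_\p$ are \'etale over $\oo_\p$.
\item For $\p\in\cS$, a compact open set $\Omega_\p\subset\cR_\p\cap L_\p^\times$ that meets $W^0(k_\p)$.
\item An open set $\Omega_\infty$, relatively compact in $L_\infty^\times$, that meets $W^0(k_\infty)$.
\end{itemize}
Let $z=P^\kappa$, where $\kappa>0$ is a small constant.

\begin{definition}
A \emph{twist} is an element $\mu\in R\cap A^\times$ with the following properties.
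\begin{itemize}
\item $\N\mu<z$ and $|\mu|\leq z$.
\item $\mu\cO$ is a product of primes of degree one over $k$ that lie above distinct primes outside $\cS$.
\item $\mu=s_\infty^2$ with $s_\infty\in A_\infty^\times$, and $\mu=s_\p^2$ with $s_\p\in R_\p^\times$ for each $\p\in\cS$.
\end{itemize}
Fix such square roots, taking them all to be $1$ if $\mu=1$. Let $\Xi(\mu)$ be the set of $\xi\in\cR$ such that
\[
b\mu n(\xi)\in V,\qquad s_\infty\xi\in P\Omega_\infty,\qquad s_\p\xi\in\Omega_\p\quad(\p\in\cS),
\]
and such that $\xi\in\cR_\p^\times$ for all $\p\notin\cS$ with $\N\p<z$.
\end{definition}

\begin{proposition}\label{prop:sieve}
If $\kappa$ is sufficiently small and $P$ is sufficiently large, then every twist $\mu$ satisfies
\[
\#\Xi(\mu)\gg\frac{P^{4d}}{(\log P)^r\,\N\mu}\prod_{\fP\mid\mu}\Big(1-\frac1{\N\fP}\Big)^6.
\]
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm:count} with $c=b\mu$ and $w(\xi)=w_0(s_\infty\xi)$. Here $w_0:L_\infty\to[0,1]$ is a fixed smooth function, supported in $\Omega_\infty$ and positive at some point of $W^0(k_\infty)$. A change of variables gives $\mathfrak J=\mathfrak J_0/\N\mu$, where $\mathfrak J_0$ is the singular integral for $b$ and $w_0$. The map $\xi\mapsto\varpi(bn(\xi))$ is a submersion on $L_\infty^\times$. So it pushes $w_0\,d\xi$ forward to a smooth density that is positive at $0$, and Fourier inversion gives $\mathfrak J_0>0$.

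Suppose that $\phi$ is the indicator function of a product of compact open sets $U_\p\subset\cR_\p$, with $U_\p=\cR_\p$ for almost all $\p$. The Chinese remainder theorem and orthogonality give $\mathfrak S=d_k^2\prod_\p\sigma_\p(U_\p)$, where
\[
\sigma_\p(U)=\lim_{j\to\infty}\N\p^{2j}\operatorname{vol}\{\xi\in U:\varpi(cn(\xi))\equiv0\bmod\p^j\}.
\]
For $\p\in\cS$, the number $\sigma_\p(s_\p^{-1}\Omega_\p)$ does not depend on $\mu$, and it is positive by the submersion property. For $\p\notin\cS$ with $\p\nmid N_{A/k}(\mu)$, Lemmas \ref{lem:den} and \ref{lem:weyl}(i) give
\begin{equation}\label{eq:sigma1}
\sigma_\p(\cR_\p)=1+O(\N\p^{-2}).
\end{equation}

We now compute $\sigma_\p(\cR_\p^\times)$ for $\p\notin\cS$. Let $\chi(\fP)=\pm1$ according as $\fP$ is split or inert in $L$. The norm $\cR_\p^\times\to R_\p^\times$ is a surjective homomorphism, and the ratio of the volumes of these groups is $\prod_{\fP\mid\p}(1-\chi(\fP)/\N\fP)$. The linear map $u\mapsto\varpi(cu)$ sends $R_\p$ onto $\oo_\p^2$. Indeed, $cR_\p$ is either $R_\p$ or a prime of degree one, so $cR_\p+\Lambda_\p=R_\p$. It follows that
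\[
\sigma_\p(\cR_\p^\times)=\frac{\#\{u\in(R/\p R)^\times:cu\in\Lambda/\p\Lambda\}}{\N\p^2}\prod_{\fP\mid\p}\Big(1-\frac{\chi(\fP)}{\N\fP}\Big).
\]
If $\p\mid N_{A/k}(\mu)$, then $cu$ must be a non-zero point of one particular line, and one component of $u$ is free. The numerator is $(\N\p-1)^2$, so $\sigma_\p(\cR_\p^\times)\geq(1-1/\N\p)^6$. Otherwise the numerator is $(\N\p-1)(\N\p+1-\rho_A(\p))$, where $\rho_E(\p)$ denotes the number of primes of $E$ of degree one over $\p$. In that case
\begin{equation}\label{eq:sigma2}
\sigma_\p(\cR_\p^\times)=1-\frac{\rho_L(\p)}{\N\p}+O(\N\p^{-2}).
\end{equation}
The errors in \eqref{eq:sigma1} and \eqref{eq:sigma2} are uniform in $\mu$, and by the choice of $\cS$ both densities exceed $1/2$.

Consider the $\xi\in\cR$ with $cn(\xi)\in V$ that satisfy the conditions at $\cS$ and are units at the primes dividing $N_{A/k}(\mu)$. Give them the weight $w(\xi/P)$. The main term for their total weight is
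\[
\mathscr X\gg\frac{P^{4d}}{\N\mu}\prod_{\fP\mid\mu}\Big(1-\frac1{\N\fP}\Big)^6.
\]
The \emph{sifting primes} are the $\p\notin\cS$ with $\p\nmid N_{A/k}(\mu)$ and $\N\p<z$. For a rational prime $p$, say that $p$ \emph{meets} $\xi$ if $\xi\notin\cR_\p^\times$ for some sifting prime $\p\mid p$. Define a multiplicative function $g$ on square-free integers by
\[
1-g(p)=\prod_{\p\mid p,\ \p\text{ sifting}}\frac{\sigma_\p(\cR_\p^\times)}{\sigma_\p(\cR_\p)}.
\]
Let $e$ be square-free. By Theorem \ref{thm:count} with $T\ll(ez)^C$, the $\xi$ that are met by every prime $p\mid e$ have total weight
\[
g(e)\mathscr X+O((ez)^CP^{4d-1/50}).
\]
By \eqref{eq:sigma1} and \eqref{eq:sigma2}, $g(p)$ is $O(1/p)$ and is bounded away from $1$, uniformly in $\mu$. So the sieve has bounded dimension. The fundamental lemma \cite[Corollary 6.10]{FI}, at level $z^s$, shows that the $\xi$ met by no prime have total weight
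\[
\mathscr X\prod_{p<z}(1-g(p))\,\big(1+O(\mathrm e^{-s})\big)+O\big(z^{C(s+1)}P^{4d-1/50}\big).
\]
Mertens' theorem for the $r$ fields $L_i$ shows that the product is $\gg(\log z)^{-r}$. We choose $s$ large and then $\kappa$ small. As $w\leq1$, the result follows.
\end{proof}

We fix such a $\kappa\leq1/4$. The next lemma removes square factors by the lattice argument of Greaves \cite{Greaves}.

\begin{lemma}\label{lem:sqfree}
Let $\mathscr M$ be a set of twists that generate distinct ideals. To each pair $(\mu,\xi)$ with $\mu\in\mathscr M$ and $\xi\in\Xi(\mu)$ attach $\nu=b\mu n(\xi)=x+y\theta$. After discarding $O(P^{4d}/z)$ pairs, the following hold.
\begin{itemize}
\item[(i)] $N_{A/k}(\nu)$ is not divisible by the square of any prime outside $\cS$.
\item[(ii)] Each point $(x:y)\in\PP^1(k)$ arises from $O(1)$ pairs.
\end{itemize}
\end{lemma}

\begin{proof}
All conjugates of $\nu$ are $\asymp P^2$, and its valuations above $\cS$ are bounded. The part of $\nu\cO$ above the primes $\p\notin\cS$ with $\N\p<z$ is $\mu\cO$. So $\nu$ determines $\mu$, and (i) holds at these primes. The ideal of $L$ generated by $\xi$ divides $\nu$. It consists of a bounded part above $\cS$ and of $O(1/\kappa)$ primes of norm at least $z$, so there are $O(1)$ choices for it. Since $s_\infty\xi\in P\Omega_\infty$, each ideal gives $O(1)$ elements $\xi$. Thus each $\nu$ arises from $O(1)$ pairs, and it suffices to count the $\nu$ that we discard.

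First discard the $\nu$ that lie in $\p\Lambda$ for some $\p$ with $\N\p\geq z$. There are $\ll\sum_{\N\p\geq z}P^{4d}/\N\p^2\ll P^{4d}/z$ of these. If two of the remaining $\nu$ are proportional over $k$, their ratio is an $\cS$-unit whose absolute values are all bounded. This proves (ii).

Suppose next that $\p^2\mid N_{A/k}(\nu)$, where $\p\notin\cS$ and $z\leq\N\p\leq P^{15d/4}$. Then $\nu$ lies in one of at most four $\oo$-sublattices of $\Lambda$ of index $\N\p^2$, given by the roots of $F$ modulo $\p^2$. The elements of size $O(P^2)$ in such a lattice either lie on one $k$-line or number $O(P^{4d}/\N\p^2)$. By (ii) we therefore discard
\[
\ll\sum_{z\leq\N\p\leq P^{15d/4}}\Big(1+\frac{P^{4d}}{\N\p^2}\Big)\ll\frac{P^{4d}}z
\]
elements $\nu$.

Finally, suppose that $N_{A/k}(\nu)\oo=\p^2\mathfrak e$ with $\N\p>P^{15d/4}$. Then $\N\mathfrak e\ll P^{d/2}$. For a given $\mathfrak e$, the element $N_{A/k}(\nu)$ lies in one of $O(1)$ classes of $k^\times/k^{\times2}$. Fix the class. For each large prime $\mathfrak l\nmid\mathfrak e$, the separable quartic form $N_{A/k}(x+y\theta)$ is then either zero or in a prescribed square class modulo $\mathfrak l$. By Hasse's bound this excludes at least a third of the pairs $(x,y)$ modulo $\mathfrak l$. The large sieve \cite[Chapter 12]{SerreMW}, applied with the primes $\mathfrak l\nmid\mathfrak e$ of norm at most $P^d$, leaves $O(P^{3d}\log P)$ pairs. Summing over $\mathfrak e$ gives $O(P^{7d/2}\log P)$, which is acceptable.
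\end{proof}

\subsection{Local solubility}
Let $f$ be a fibration and $m$ a closed point of $\PP^1_k$. Call a prime of $k(m)$ \emph{good} if it is unramified for the Galois action on the geometric components of $X_m$ of multiplicity one, and its Frobenius element fixes one of these components. Good primes have density $\delta_m(f)$. The following lemma is standard, compare \cite{LSm,LM}.

\begin{lemma}\label{lem:solub}
For all but finitely many primes $\p$ of $k$ the following holds. If $t\in\PP^1(k)$ and $X_t(k_\p)=\varnothing$, then there are a closed point $m$ with $\delta_m(f)<1$ and a prime $\fP$ of $k(m)$ of degree one over $\p$, such that $\fP$ is not good and $t\equiv m$ modulo $\fP$.
\end{lemma}

\begin{proof}
Let $X^\circ\subset X$ be the locus where $f$ is smooth. Outside a finite set $\Sigma_0$ of closed points, its fibres are non-empty and geometrically integral. For $m\in\Sigma_0$, the fibre $X^\circ_m$ maps with geometrically integral fibres onto the spectrum of an \'etale $k(m)$-algebra. The geometric points of this spectrum are the geometric components of $X_m$ of multiplicity one. We spread out all this structure away from finitely many primes.

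Suppose that the reduction of $t$ modulo $\p$ avoids $\Sigma_0$, or meets it at a good prime. Then the fibre of the model of $X^\circ$ over this reduction has a geometrically integral component. If $\N\p$ is large, this component has a rational point by the Lang--Weil estimates, and Hensel's lemma lifts it to $X_t(k_\p)$. When $\delta_m(f)=1$, every unramified prime of $k(m)$ is good. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LS}}
The upper bound is \cite[Theorem 1.2]{LSm}, so we prove the lower bound. Let $t_0\in\PP^1(k)$ have a smooth and everywhere locally soluble fibre. This fibre is geometrically integral, so $\delta_{t_0}(f)=1$. Let $\Sigma$ be the set of closed points with $\delta_m(f)<1$, and let $L_m$ be a quadratic extension of $k(m)$ that splits $X_m$. Add rational points other than $t_0$ to $\Sigma$, with arbitrary quadratic extensions $L_m$, until $\Sigma$ has degree $4$. For every $m\in\Sigma$, all but finitely many of the primes that split in $L_m$ are good.

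A change of coordinates alters the height by a bounded factor. We may therefore assume that $t_0=(1:0)$, and that $\Sigma$ is the zero set of $N_{A/k}(x+y\theta)$ with $A=k[\theta]$ as in \S\ref{s:count}. The fields $K_i$ are the $k(m)$, and we choose $a$ so that the $L_i$ are the $L_m$. Put
\[
\delta=\sum_{m\in\Sigma}\delta_m(f)=r-\Delta(f).
\]

We apply \S\ref{ss:sieve} with $b=1$. We take $\cS$ so large that Lemma \ref{lem:solub} holds outside it, and that every prime of $A$ outside $\cS$ which splits in $L$ is good. Note that $1\in W^0(k)$. For $v\in\cS\cup\{\infty\}$ let $\Omega_v$ be a small neighbourhood of $1$. By the implicit function theorem we may arrange that the fibre over $(x:y)$ has a $k_v$-point whenever $x+y\theta\in n(\Omega_v)$.

Suppose that $\mu$ is a twist composed of good primes, that $\xi\in\Xi(\mu)$, and that $\nu=\mu n(\xi)=x+y\theta$ satisfies Lemma \ref{lem:sqfree}(i). We claim that the fibre over $(x:y)$ is everywhere locally soluble. For $v\in\cS\cup\{\infty\}$ this holds because $\nu=n(s_v\xi)$. Let $\p\notin\cS$. Then $x$ and $y$ are not both in $\p$. A prime $\fP$ above $\p$ that divides $\nu$ either divides $\mu$, or divides $n(\xi)$ exactly once. In the second case it splits in $L$. In both cases it is good, so Lemma \ref{lem:solub} proves the claim.

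Also $H(x:y)\ll P^{2d}$. By Proposition \ref{prop:sieve} and Lemma \ref{lem:sqfree}, with $P^{2d}$ a small constant multiple of $B$, it remains to find a set $\mathscr M$ of twists that are composed of good primes, generate distinct ideals, and satisfy
\begin{equation}\label{eq:mass}
\sum_{\mu\in\mathscr M}\vartheta(\mu\cO)\gg(\log z)^\delta,\qquad\text{where}\quad\vartheta(\mathfrak a)=\frac1{\N\mathfrak a}\prod_{\fP\mid\mathfrak a}\Big(1-\frac1{\N\fP}\Big)^6.
\end{equation}

Let $\mathfrak f$ be a power of $\prod_{\p\in\cS}\p$ such that every element of $1+\mathfrak f\cO_\p$ is the square of an element of $R_\p^\times$, for all $\p\in\cS$. Let $\mathscr C$ be the product of the narrow ray class groups of the $K_i$ modulo $\mathfrak f$. Let $\mathscr G$ be the set of good primes of $\cO$ that have degree one over a prime outside $\cS$. Call an ideal \emph{admissible} if it is a product of primes of $\mathscr G$ lying above distinct primes of $k$. By the unit theorem, an admissible ideal with trivial class in $\mathscr C$ has a totally positive generator $\mu\equiv1$ modulo $\mathfrak f$ with $|\mu|\ll\N\mu$. If $\N\mu\ll z^{1/2}$ and $z$ is large, then $\mu$ is a twist.

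Let $\mathscr C'$ be the subgroup generated by the classes that contain infinitely many primes of $\mathscr G$. Every class $c\in\mathscr C'$ contains an admissible ideal, and we fix one such ideal $\mathfrak a_c$. Remove from $\mathscr G$ the finitely many primes whose class is not in $\mathscr C'$, and those that lie above a prime dividing some $N_{A/k}(\mathfrak a_c)$. Call the remaining set $\mathscr G'$. If $\mathfrak a$ is admissible and composed of primes of $\mathscr G'$, then $\mathfrak a\mathfrak a_{[\mathfrak a]^{-1}}$ is admissible and has trivial class. Moreover it determines $\mathfrak a$.

Let $\mathfrak a$ run over the admissible ideals composed of primes of $\mathscr G'$ with norm at most $Y$. By Chebotarev's theorem,
\[
\sum_{\mathfrak a}\vartheta(\mathfrak a)=\prod_{\N\p\leq Y}\Big(1+\sum_{\fP\in\mathscr G',\ \fP\mid\p}\vartheta(\fP)\Big)\asymp(\log Y)^\delta.
\]
The mean of $\log\N\mathfrak a$ with respect to the weights $\vartheta(\mathfrak a)$ is at most $\sum_{\N\fP\leq Y}(\log\N\fP)/\N\fP\ll\log Y$. So if $Y$ is a sufficiently small fixed power of $z$, at least half of the sum comes from ideals with $\N\mathfrak a\leq z^{1/2}$. Generators of the corresponding ideals $\mathfrak a\mathfrak a_{[\mathfrak a]^{-1}}$ give \eqref{eq:mass}.

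We conclude that $N_{\rm loc}(f,B)\gg P^{4d}(\log P)^{\delta-r}\asymp B^2(\log B)^{-\Delta(f)}$.\qed

\subsection{Proof of Theorem \ref{thm:conic}}
A non-split fibre of a conic bundle is a pair of lines that are conjugate over a quadratic extension of $k(m)$. So it is split by that extension and has $\delta_m(f)=1/2$. Hence $\Delta(f)=n/2$ and Theorem \ref{thm:LS} applies. Conics satisfy the Hasse principle, so $N(f,B)=N_{\rm loc}(f,B)+O(1)$.\qed

\section{The fibration method in rank four}\label{s:fib}

We recall the auxiliary varieties of Harpaz and Wittenberg \cite[\S9.2]{HW}. Let $\Sigma\subset\mathbb A^1_k$ be a finite set of closed points, and let $a_m\in k(m)$ be the coordinate of $m\in\Sigma$. Choose finite extensions $L_m/k(m)$ and elements $b_m\in k(m)^\times$. Let $Z_m\subset R_{L_m/k}\mathbb A^1$ be the locus where at least two geometric coordinates vanish. Define
\[
W\subset(\mathbb A^2\setminus\{0\})\times\prod_{m\in\Sigma}(R_{L_m/k}\mathbb A^1\setminus Z_m)
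\]
by the equations $x-a_my=b_mN_{L_m/k(m)}(\xi_m)$ for $m\in\Sigma$. This variety is smooth and geometrically integral. It satisfies \emph{strong approximation off $v_0$} if $W(k)$ is dense in the projection of $W(\mathbf A_k)$ to the places other than $v_0$.

We use the following result. It is the combination of the fibration theorem under Conjecture $\mathrm F_+$, proved in \cite[\S4]{HWW}, with \cite[Proposition 6.1]{HWW}, which deduces that conjecture from strong approximation.

\begin{proposition}[Harpaz--Wei--Wittenberg]\label{prop:HWW}
Let $f:X\to\PP^1_k$ be a fibration with rationally connected geometric generic fibre. Assume that its non-split fibres lie over $\Sigma$, and that $L_m$ splits $X_m$ for every $m\in\Sigma$. Assume that for every choice of the $b_m$, the variety $W$ satisfies strong approximation off every finite place. If $X_t(k)$ is dense in $X_t(\mathbf A_k)^{\Br(X_t)}$ for all but finitely many $t\in\PP^1(k)$, then $X(k)$ is dense in $X(\mathbf A_k)^{\Br(X)}$.
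\end{proposition}

\begin{theorem}\label{thm:SA}
Assume that $\Sigma$ has degree $4$ and that every $L_m/k(m)$ is quadratic. Then $W$ satisfies strong approximation off every finite place $v_0$ of $k$.
\end{theorem}

\begin{proof}
After rescaling $y$ and the $\xi_m$, the equations become $x+y\theta=bn(\xi)$ with $b\in R\cap A^\times$, in the notation of \S\ref{ss:sieve}. We identify a point of $W$ with its coordinate $\xi$. Then $W^0$ is a dense open subset of $W$, and it is stable under multiplication by non-zero scalars.

Let $(\xi_v)\in W(\mathbf A_k)$. Let $\cS$ be a finite set of primes that contains $v_0$ and is large enough for \S\ref{ss:sieve}, and outside which $\xi_v$ is an integral point of the natural model of $W$. We must find a point of $W(k)$ that is close to $\xi_v$ at infinity and at $\cS\setminus\{v_0\}$, and is integral on this model outside $\cS$. As $W$ is smooth, we may assume that $\xi_v\in W^0(k_v)$ for all $v\in\cS\cup\{\infty\}$.

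Let $h$ be the class number of $k$. Fix an integer $e$ so large that $\p^{eh}\xi_\p\subset\cR_\p$ for all $\p\in\cS$. For $j\geq e$ let $\varrho_j$ be a generator, chosen as in (G1), of the ideal
\[
v_0^{jh}\prod_{\p\in\cS\setminus\{v_0\}}\p^{eh},
\]
and put $P_j=(\N\varrho_j)^{1/d}$. By compactness we may pass to a subsequence along which $\varrho_j/P_j\to u_\infty$ in $k_\infty^\times$, and $\varrho_j\to u_\p$ in $k_\p^\times$ for each $\p\in\cS\setminus\{v_0\}$. Put $u_{v_0}=\varrho_e$. For $v\in\cS\cup\{\infty\}$ let $\Omega_v$ be a small neighbourhood of $u_v\xi_v\in W^0(k_v)$.

Apply Proposition \ref{prop:sieve} and Lemma \ref{lem:sqfree} with $P=P_j$ and $\mathscr M=\{1\}$. For large $j$ they give $\xi\in\Xi(1)$ such that $N_{L/k}(\xi)$ is square-free outside $\cS$. The point $\xi/\varrho_j\in W^0(k)$ is as close as we wish to $\xi_v$ at infinity and at $\cS\setminus\{v_0\}$. Let $\p\notin\cS$. Then $\varrho_j$ is a unit at $\p$, and at most one of the eight geometric coordinates of $\xi$ vanishes modulo $\p$. So the reduction of $\xi/\varrho_j$ avoids every $Z_m$, and $(x,y)$ does not reduce to zero. The point is therefore integral at $\p$, as required.
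\end{proof}

\subsection{Proof of Theorem \ref{thm:fib}}
In rank at most $3$ the result is proved in \cite{HWW}. In rank $4$, choose the coordinate on $\PP^1$ so that the fibre at infinity is split, and let $\Sigma$ be the non-split locus. Theorem \ref{thm:SA} verifies the hypothesis of Proposition \ref{prop:HWW}.\qed

\end{document}
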